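\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}

\newcommand\R{{\mathbb R}}
\newcommand\C{{\mathbb C}}
\newcommand\Z{{\mathbb Z}}
\newcommand\Sph{{\mathbb S}}
\newcommand\T{{\mathbb T}}
\newcommand\p{{\mathbb P}}
\newcommand\PP{{\mathcal P}}
\newcommand\MM{{\mathcal M}}
\newcommand\id{{\mathrm{id}}}
\DeclareMathOperator{\Symp}{Symp}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\sgn}{sgn}

\title[Bernoulli shifts as birational diffeomorphisms]{Bernoulli shifts as birational diffeomorphisms of the sphere}
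\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Katok showed that the sphere carries area-preserving Bernoulli diffeomorphisms, and Gerber that they can be taken real analytic. We prove that they can be taken birational, and that their entropy can be prescribed. More precisely, every Bernoulli shift of finite positive entropy is isomorphic to an area-preserving diffeomorphism of the round sphere which is given, as is its inverse, by rational functions without real poles. It follows that every totally ergodic area-preserving diffeomorphism of a closed surface with positive entropy is measurably isomorphic to a real Cremona transformation. Along the way we show that birational maps are dense in the group of area-preserving diffeomorphisms of the sphere.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Ornstein's theorem asserts that two Bernoulli shifts are isomorphic as soon as they have the same entropy \cite{Ornstein1970}. A probability-preserving transformation is called Bernoulli if it is isomorphic to such a shift. The realisation problem, which goes back to von Neumann, asks which probability-preserving transformations are isomorphic to a volume-preserving diffeomorphism of a compact manifold. It can be posed for each manifold and each class of regularity. Katok showed that every compact surface carries an area-preserving Bernoulli diffeomorphism of class $C^\infty$ \cite{Katok1979}. Real analytic examples were then obtained by Gerber \cite{Gerber1985} (see also \cite{GerberKatok1982,LewowiczLima1986}). We study the next class of regularity, that of rational maps.

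Let $\Sph \subseteq \R^3$ be the unit sphere, $\omega$ its area form, and $\mu$ the associated probability measure. A \emph{birational diffeomorphism} of $\Sph$ is a bijection $f \colon \Sph \to \Sph$ such that both $f$ and $f^{-1}$ have the form
\[ p \mapsto \left( \frac{P_1(p)}{P_0(p)}, \frac{P_2(p)}{P_0(p)}, \frac{P_3(p)}{P_0(p)} \right), \]
where the $P_i$ are real polynomials and $P_0$ has no zero on $\Sph$. Stereographic projection turns such a map into a real Cremona transformation of the plane. Write $\Symp(\Sph)$ for the group of $C^\infty$ diffeomorphisms preserving $\omega$, and $\Aut_\omega(\Sph)$ for the subgroup of those which are birational diffeomorphisms.

\begin{question} \label{question: realisation}
Does $\Aut_\omega(\Sph)$ contain an ergodic element? Which Bernoulli shifts are isomorphic to elements of $\Aut_\omega(\Sph)$?
\end{question}

On the torus $\{ |z| = |w| = 1 \}$, ergodic birational maps are easy to find. The monomial map $(z,w) \mapsto (z^2w, zw)$ is Anosov, and it can be deformed by means of Blaschke products \cite{PujalsShub2008}. Its quotient by $(z,w) \mapsto (z^{-1},w^{-1})$ acts on a topological sphere, but this sphere lies in the Cayley cubic and has four singular points. The smooth sphere has no Anosov diffeomorphism, and its polynomial automorphisms are isometries \cite{Totaro2007}.

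If the area is disregarded, birational diffeomorphisms are plentiful. The following result is due to Koll\'ar and Mangolte \cite{KollarMangolte2009}, and builds on work of Lukacki\u{\i} \cite{Lukackii1977}.

\begin{theorem} \label{theorem: KM}
Birational diffeomorphisms are dense in the group of all diffeomorphisms of $\Sph$.
\end{theorem}

This does not answer Question~\ref{question: realisation}. The approximating maps need not preserve the area, and ergodicity need not survive even an area-preserving perturbation. To our knowledge, no ergodic element of $\Aut_\omega(\Sph)$ was known. Since a diffeomorphism of a compact manifold has finite entropy, the next statement answers the question completely.

\begin{theorem}[Main Theorem] \label{theorem: main}
For every real number $\eta>0$, there exists $g \in \Aut_\omega(\Sph)$ such that $(\Sph,\mu,g)$ is isomorphic to the Bernoulli shift of entropy $\eta$. The Lyapunov exponents of $g$ are $\pm \eta$ almost everywhere.
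\end{theorem}

Recall that a transformation is totally ergodic if all its positive powers are ergodic.

\begin{corollary} \label{corollary: smooth implies birational}
Any totally ergodic area-preserving $C^\infty$ diffeomorphism of a closed surface with positive entropy is measurably isomorphic to an element of $\Aut_\omega(\Sph)$.
\end{corollary}

The algebraic part of the proof is a conservative version of Theorem~\ref{theorem: KM}, with a parameter and with interpolation.

\begin{theorem} \label{theorem: density}
Let $(f_t)_{t \in [0,1]}$ be a smooth path in $\Symp(\Sph)$, let $\Sigma \subseteq \Sph$ be finite, and let $r \ge 1$. Then $(f_t)$ can be approximated in the $C^r$ topology, uniformly in $t$, by paths $(g_t)$ in $\Aut_\omega(\Sph)$ such that:
\begin{enumerate}
\item $t \mapsto g_t$ is continuous for the $C^\infty$ topology;
\item for each $t$, the maps $f_t$ and $g_t$ have the same $1$-jet at every point of $\Sigma$.
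\end{enumerate}
In particular, $\Aut_\omega(\Sph)$ is dense in $\Symp(\Sph)$.
\end{theorem}

In Appendix~\ref{section: other surfaces} we treat the other real rational surfaces. There, a birational diffeomorphism means a real birational map which is defined, as is its inverse, at all real points.

\begin{proposition} \label{proposition: all rational surfaces}
Let $X$ be a smooth projective real surface which is rational over $\R$, and let $\eta>0$. Some birational diffeomorphism of $X(\R)$ preserves a probability measure in the Lebesgue class, for which it is Bernoulli of entropy $\eta$.
\end{proposition}

Several ideas in the proofs come from earlier work. The twisting maps that we use are those of Huisman and Mangolte \cite{HuismanMangolte2009}. Approximating a flow by products of shears is the method of Anders\'en \cite{Andersen1990}, used for polynomial symplectic maps by Turaev \cite{Turaev2003}. Slowing down a toral map at four points and passing to the quotient is Katok's construction. Gerber, and Lewowicz and Lima de S\'a, showed that maps of this kind are stable under perturbations which preserve finitely many jets. We prove directly the version that we need, in which only $1$-jets are prescribed. For area-preserving Anosov maps of small entropy, see \cite{HuJiangJiang2017,BochiKatokRH2022}.

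Our construction gives no useful bound on the degree, and it is tied to dimension two.

\begin{question}
What is the least degree of an ergodic element of $\Aut_\omega(\Sph)$? Does Theorem~\ref{theorem: main} have an analogue on spheres of every dimension $n \ge 3$?
\end{question}

The plan is the following. Theorem~\ref{theorem: density} is proven in Section~\ref{section: density}. In Section~\ref{section: monotone} we consider diffeomorphisms which increase a field of quadratic forms outside a finite set. They are Bernoulli by a criterion of Katok and Burns, and we show that their entropy varies continuously (Proposition~\ref{proposition: monotone}). Section~\ref{section: saddle} contains a local computation. It is used in Section~\ref{section: models} to build a family of such diffeomorphisms of the sphere whose entropy tends to zero (Proposition~\ref{proposition: models}). In Section~\ref{section: stability} we check that perturbations which preserve four $1$-jets still increase the form. Theorem~\ref{theorem: main} and its corollary are deduced in Section~\ref{section: conclusion}.

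\section{The group $\Aut_\omega(\Sph)$ is dense in $\Symp(\Sph)$} \label{section: density}

This section is devoted to Theorem~\ref{theorem: density}. All the birational maps used in its proof are products of the following ones.

\begin{definition}
Let $a \in \R^3$ be a unit vector and let $P$ be a real polynomial in one variable. The twist $\tau_{a,P} \colon \Sph \to \Sph$ is given by
\[ \tau_{a,P}(p) = p + \frac{2u}{1+u^2} \, a \times p + \frac{2u^2}{1+u^2} \, a \times (a \times p), \qquad u := P(a \cdot p). \]
\end{definition}

This map rotates $p$ about the axis $a$ by the angle $2 \arctan P(a \cdot p)$, so its inverse is $\tau_{a,-P}$. Let $\ell = a \cdot p$ be the height and $\theta$ the longitude. Then $\omega = \pm d\ell \wedge d\theta$, and the twist reads $(\ell,\theta) \mapsto (\ell, \theta + 2\arctan P(\ell))$. Hence $\tau_{a,P}$ belongs to $\Aut_\omega(\Sph)$.

For a smooth function $H$ on $\R^3$, set $X_H(p) := \nabla H(p) \times p$. Up to a sign convention, this is the Hamiltonian vector field of the restriction of $H$ to $\Sph$. Let $\PP_d$ be the space of real polynomials of degree at most $d$ on $\R^3$.

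\begin{lemma} \label{lemma: Phi}
For each $d$, there is a map $\Phi \colon \PP_d \to \Aut_\omega(\Sph)$ such that $(H,p) \mapsto \Phi(H)(p)$ is smooth, $\Phi(0) = \id$, and
\[ \left. \frac{d}{ds} \right|_{s=0} \Phi(sH) = X_H \quad \text{for all } H \in \PP_d. \]
\end{lemma}

\begin{proof}
Powers of linear forms span $\PP_d$. Hence this space has a basis of elements $H_i(p) = F_i(a_i \cdot p)$, $1 \le i \le N$, where the $a_i$ are unit vectors and the $F_i$ are polynomials in one variable. The vector field $X_{H_i}(p) = F_i'(a_i \cdot p) \, a_i \times p$ is the derivative at $s=0$ of $\tau_{a_i, sF_i'/2}$. We may therefore take
\[ \Phi \Big( \sum_i s_i H_i \Big) := \tau_{a_1, s_1F_1'/2} \circ \dots \circ \tau_{a_N, s_NF_N'/2}. \qedhere \]
\end{proof}

\begin{lemma} \label{lemma: approximation}
Let $r \ge 1$. Any smooth path $(f_t)_{t \in [0,1]}$ in $\Symp(\Sph)$ is a uniform $C^r$ limit of paths in $\Aut_\omega(\Sph)$ which are continuous for the $C^\infty$ topology.
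\end{lemma}

\begin{proof}
Every orientation-preserving diffeomorphism of $\Sph$ is isotopic to the identity \cite{Smale1959}. By Moser's argument \cite{Moser1965}, $f_0$ is then joined to the identity by a smooth path in $\Symp(\Sph)$. After extending and reparametrising $(f_t)$, we may assume that $f_0 = \id$.

As $H^1(\Sph,\R) = 0$, the isotopy $(f_t)$ is generated by vector fields $X_{H_t}$, where $H_t(p)$ is smooth in $(t,p)$. Approximate this function in $C^{r+2}$ on $[0,1] \times \Sph$ by a polynomial. The corresponding isotopy approximates $(f_t)$ in $C^r$, uniformly in $t$. So we may also assume that all the $H_t$ lie in one space $\PP_d$.

Let $n$ be a large integer and set $t_k := k/n$. Define a path in $\Aut_\omega(\Sph)$ by $g_0 := \id$ and
\[ g_t := \Phi \big( (t-t_k) H_{t_k} \big) \circ g_{t_k} \quad \text{for } t_k \le t \le t_{k+1}. \]
It is continuous for the $C^\infty$ topology.

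To compare it with $(f_t)$, let $J$ be the manifold of $r$-jets of local diffeomorphisms of $\Sph$, with a Riemannian metric. Diffeomorphisms of $\Sph$ act on $J$ by left composition. Fix a compact neighbourhood $W \subseteq J$ of the set of all jets $j^r_p f_t$. The actions on $J$ of $\Phi(sH_t)$ and of $f_{t+s} \circ f_t^{-1}$ depend smoothly on $(s,t)$. At $s=0$ both are the identity, and they have the same derivative in $s$. Hence there is a constant $L$ with the following property: for small $s \ge 0$, these two actions differ by at most $Ls^2$ on $W$, and the first one multiplies the distance between nearby points of $W$ by at most $1+Ls$.

Set $\epsilon(t) := \max_p \dist (j^r_p g_t, j^r_p f_t)$. As long as $\epsilon(t_k)$ is small, we obtain
\[ \epsilon(t) \le (1+L/n) \, \epsilon(t_k) + L/n^2 \quad \text{for } t_k \le t \le t_{k+1}. \]
Since $\epsilon(0) = 0$, an induction on $k$ gives $\epsilon(t) \le e^L/n$ for all $t$, provided that $n$ is large.
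\end{proof}

Let $\Sigma \subseteq \Sph$ be finite. Denote by $J_\Sigma$ the manifold of families $(q_p,A_p)_{p \in \Sigma}$, where $q_p \in \Sph$ and $A_p \colon T_p\Sph \to T_{q_p}\Sph$ is a linear map preserving $\omega$. Each $f \in \Symp(\Sph)$ defines a point $j(f) := (f(p), D_pf)_{p \in \Sigma}$ of $J_\Sigma$.

\begin{lemma} \label{lemma: section}
If $d$ is large, there is a smooth map $\sigma$ from a neighbourhood of $j(\id)$ in $J_\Sigma$ to $\PP_d$, such that $\sigma(j(\id)) = 0$ and $j(\Phi(\sigma(\zeta))) = \zeta$ for all $\zeta$.
\end{lemma}

\begin{proof}
It suffices to check that $H \mapsto j(\Phi(H))$ is a submersion at $0$. Take Darboux coordinates around the points of $\Sigma$. A tangent vector to $J_\Sigma$ at $j(\id)$ consists of a vector and a traceless $2 \times 2$ matrix at each of these points. The differential of our map sends $H$ to $(X_H(p), D_pX_H)_{p \in \Sigma}$. Any vector and any traceless matrix arise in this way from a suitable $2$-jet of $H|_{\Sph}$ at $p$. For large $d$, these finitely many $2$-jets can be prescribed independently by polynomial interpolation.
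\end{proof}

\begin{proof}[Proof of Theorem~\ref{theorem: density}]
Let $(\tilde g_t)$ be an approximation of $(f_t)$ given by Lemma~\ref{lemma: approximation}. The maps $\tilde g_t^{-1} \circ f_t$ are uniformly $C^1$-close to the identity, so we can set
\[ K_t := \sigma \big( j(\tilde g_t^{-1} \circ f_t) \big) \quad \text{and} \quad g_t := \tilde g_t \circ \Phi(K_t). \]
The path $(g_t)$ is continuous and satisfies $j(g_t) = j(f_t)$. When $(\tilde g_t)$ tends to $(f_t)$, the polynomials $K_t$ tend uniformly to $0$ in a fixed space $\PP_d$. Hence $(g_t)$ tends to $(f_t)$ as well.
\end{proof}

\section{Any monotone diffeomorphism is Bernoulli} \label{section: monotone}

Throughout this section, $M$ is a closed connected surface with an area form, $\mu$ is the normalised area, and $\Symp(M)$ is the group of $C^\infty$ diffeomorphisms preserving the form. We write $h(f)$ for the entropy of $f$ with respect to $\mu$. We fix a Riemannian metric and a finite, possibly empty, set $\Sigma \subseteq M$. We also fix a continuous field $Q$ of nondegenerate indefinite quadratic forms on the tangent spaces of $U := M \setminus \Sigma$.

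\begin{definition}
An element $f \in \Symp(M)$ is monotone if $f(\Sigma) = \Sigma$ and $f^*Q - Q$ is positive definite at every point of $U$. The set of monotone elements is denoted by $\MM(Q)$.
\end{definition}

This set is stable under composition. We will establish the following.

\begin{proposition} \label{proposition: monotone}
Every $f \in \MM(Q)$ is Bernoulli, with Lyapunov exponents $\pm h(f) \ne 0$ almost everywhere. Moreover, the function $h$ is continuous on $\MM(Q)$ for the $C^1$ topology.
\end{proposition}

We rely on two published results. The first one is due to Pesin \cite{Pesin1977}.

\begin{theorem} \label{theorem: Pesin}
Let $f$ be an area-preserving $C^\infty$ diffeomorphism of a closed surface, and let $\pm \chi(p)$, with $\chi(p) \ge 0$, be its Lyapunov exponents. Then $h(f) = \int \chi \, d\mu$. If $\chi > 0$ almost everywhere and $f$ is totally ergodic, then $f$ is Bernoulli.
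\end{theorem}

The second one is the case of surfaces of the criterion of Katok and Burns \cite[\S 4]{Katok1994}. Set $q := \sgn(Q) \, |Q|^{1/2}$.

\begin{theorem} \label{theorem: Katok-Burns}
Let $f \in \Symp(M)$ and let $V \subseteq U$ be open and connected. Assume the two following conditions:
\begin{enumerate}
\item $q(Df^n\xi) \ge q(\xi)$ whenever $n \ge 0$, $\xi \in T_pM$, and $p, f^n(p) \in V$.
\item There is $\varepsilon>0$ such that, for almost every $p \in V$, one can find $k,l \ge 1$ with $f^k(p), f^{-l}(p) \in V$ and
\[ q(Df^k \xi) \ge q(\xi) + \varepsilon |\xi|, \qquad q(Df^{-l} \xi) \le q(\xi) - \varepsilon |\xi| \]
for all $\xi \in T_pM$.
\end{enumerate}
Then $V$ lies, up to a null set, in a single ergodic component of $f$.
\end{theorem}

\begin{lemma} \label{lemma: ergodic}
Any $f \in \MM(Q)$ is totally ergodic.
\end{lemma}

\begin{proof}
Let $V$ be the complement of small closed discs around the points of $\Sigma$. As $U$ is invariant and $f$ is monotone, $q$ is nondecreasing along every orbit of $Df$ over $U$. This gives the first condition of Theorem~\ref{theorem: Katok-Burns}. The functions $q(Df\xi) - q(\xi)$ and $q(\xi) - q(Df^{-1}\xi)$ are continuous and positive on the compact set of unit vectors over $\overline V$. They are thus at least some $\varepsilon>0$ there. By Poincar\'e recurrence, the second condition holds, with $k$ and $l$ any forward and backward return times to $V$.

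Letting the discs shrink, we find that $f$ is ergodic. The same applies to its positive powers, which are also monotone.
\end{proof}

For $p \in U$, let $I(p) \subseteq \p(T_pM)$ be the closed interval of directions on which $Q \ge 0$. If $f$ is monotone, $Df$ sends $I(p)$ into the interior of $I(f(p))$. The intervals
\[ I_n^f(p) := Df^n \big( I(f^{-n}(p)) \big), \qquad n \ge 0, \]
therefore form a decreasing sequence.

\begin{lemma} \label{lemma: entropy formula}
Let $f \in \MM(Q)$. For almost every $p$, the intersection of the $I_n^f(p)$ is a single direction $E_f(p)$. The exponent $\chi$ is positive almost everywhere, and
\begin{equation} \label{equation: entropy}
h(f) = \int \log \big\| Df|_{E_f} \big\| \, d\mu \; \le \; \int \log \| Df \| \, d\mu.
\end{equation}
Here the norms may be taken for any Riemannian metric on $U$ whose ratio to the given one is bounded above and below.
\end{lemma}

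\begin{proof}
Give the interior of each $I(p)$ its Hilbert metric. The map $Df$ does not increase these metrics. When $p$ stays in a compact subset of $U$, the diameter of $Df(I(p))$ is bounded, and so $Df$ contracts them by a uniform factor smaller than $1$. Almost every backward orbit visits some compact subset of $U$ infinitely often. This proves the first assertion. The line field $E_f$ is measurable and invariant, and $Q$ is positive on it.

Let $\xi$ be a unit vector of $E_f(p)$, and set
\[ a(p) := \log |Df\xi|, \quad b(p) := \tfrac12 \log Q(\xi), \quad c(p) := \tfrac12 \log \frac{Q(Df\xi)}{Q(\xi)}. \]
Then $a$ is bounded, $c$ is positive, and $c = a + b \circ f - b$. Almost everywhere, the Birkhoff averages of $a$ and of $c$ converge, to limits $\bar a \in \R$ and $\bar c \in (0,+\infty]$. By recurrence, $b(f^n(p))$ is bounded along a subsequence for almost every $p$. Hence $\bar a = \bar c > 0$. Since $\bar a$ is a Lyapunov exponent, it is equal to $\chi$, and \eqref{equation: entropy} follows from Theorem~\ref{theorem: Pesin}.
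\end{proof}

\begin{proof}[Proof of Proposition~\ref{proposition: monotone}]
The first assertion follows from the two lemmas and Theorem~\ref{theorem: Pesin}. For the second one, let $f_k \to f$ in $\MM(Q)$. For almost every $p$, all the directions $E_{f_k}(p)$ and $E_f(p)$ are defined. Fix such a point.

For each $n$, the intervals $I_n^{f_k}(p)$ converge to $I_n^f(p)$ as $k \to \infty$, because $Q$ is continuous at $f^{-n}(p)$. Any limit point of $E_{f_k}(p)$ thus lies in all the $I_n^f(p)$. Hence $E_{f_k}(p) \to E_f(p)$. Dominated convergence in \eqref{equation: entropy} now gives $h(f_k) \to h(f)$.
\end{proof}

\section{A slowed-down saddle} \label{section: saddle}

Let $z = u+iv = re^{i\theta}$ be the coordinate on the Euclidean plane, and set
\[ Q := du^2 - dv^2, \qquad L^t(u,v) := (e^tu, e^{-t}v). \]
We give the quotient $\R^2/\{\pm 1\}$ the smooth structure defined by the chart
\begin{equation} \label{equation: chart}
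w := z^2/|z| = re^{2i\theta}.
\end{equation}
This chart has the three following properties:
\begin{enumerate}
\item The form $du \wedge dv$ is one half of the standard area form in $w$.
\item The Euclidean metrics satisfy $|dz| \le |dw| \le 2|dz|$.
\item The coefficients of $Q$ in the chart $w$ are smooth away from $0$ and homogeneous of degree $0$.
\end{enumerate}
The last one holds because positive homotheties commute with $z \mapsto w$.

The map induced by $L^t$ is not differentiable at $w=0$. We correct this without losing monotonicity.

\begin{lemma} \label{lemma: saddle}
There is an area-preserving flow $\phi^t$ on $\R^2$, commuting with $z \mapsto -z$ and smooth away from $0$, with the following properties.
\begin{enumerate}
\item \label{item: linear outside} For $0 \le t \le 1$ and $|z| \ge 3$, we have $\phi^t(z) = L^t(z)$.
\item \label{item: smooth in w} The induced flow is smooth in the chart $w$. It fixes $0$, and its differential there is the identity.
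\item \label{item: gain} There is $c>0$ such that, for $0 \le t \le 1$ and $z \ne 0$,
\[ (\phi^t)^*Q - Q \ge c \, t \min(|z|,1) \, |dz|^2 \quad \text{and} \quad \| D_z\phi^t \| \le 1/c. \]
\end{enumerate}
\end{lemma}

\begin{proof}
Choose a smooth function $\alpha \colon \R \to [0,1]$, equal to $1$ on $(-\infty,-3]$ and to $0$ on $[0,+\infty)$, with $|\alpha'| \le 1/2$. Set
\[ k(r) := \exp \Big( -\int_{\log r}^{+\infty} \alpha \Big) \quad \text{and} \quad H := uv \, k(r). \]
We have $k(r) = 1$ for $r \ge 1$, and $k(r) \ge \min(r,1)$ for all $r>0$. Near $0$, we have $k(r) = k_0r$ for some constant $k_0>0$. Let $\phi^t$ be the flow of $X := (H_v, -H_u)$. There is a constant $C$ such that $|X(z)| \le C|z|$ and $\|D_zX\| \le C$. In particular, the flow is complete.

\eqref{item: linear outside} On $\{r \ge 1\}$ the field $X$ generates $L^t$. If $|z| \ge 3$, then $L^t(z)$ stays in this region for $0 \le t \le 1$.

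\eqref{item: smooth in w} Near $0$ we have
\[ H = \tfrac12 k_0 \, r^3 \sin 2\theta = \tfrac12 k_0 \, |w|^2 \operatorname{Im} w. \]
This is a homogeneous cubic polynomial in the chart $w$, where the area form is constant. So $X$ is smooth in this chart and vanishes to order two at $0$.

\eqref{item: gain} The Lie derivative of $Q$ along $X$ satisfies
\[ {\mathcal L}_XQ = 2H_{uv}(du^2+dv^2) + 2 \Delta H \, du \, dv \; \ge \; (2H_{uv} - |\Delta H|) \, |dz|^2. \]
Write $\alpha$ and $\alpha'$ for their values at $\log r$, so that $rk' = \alpha k$ and $r^2k'' = (\alpha^2 - \alpha + \alpha')k$. With $m := uv/r^2$, we get
\begin{align*}
H_{uv} &= k + rk' + m^2(r^2k'' - rk') = k \big( 1 + \alpha + m^2(\alpha^2 - 2\alpha + \alpha') \big), \\
\Delta H &= m(r^2k'' + 5rk') = km(\alpha^2 + 4\alpha + \alpha').
\end{align*}
Since $|m| \le 1/2$ and $0 \le \alpha \le 1$, it follows that
\begin{align*}
2H_{uv} - |\Delta H| &\ge k \big( 2 + 2\alpha - \tfrac12(2\alpha - \alpha^2) - \tfrac12(\alpha^2 + 4\alpha) - |\alpha'| \big) \\
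&= k(2 - \alpha - |\alpha'|) \; \ge \; \tfrac12 \min(r,1).
\end{align*}
For $0 \le t \le 1$, Gr\"onwall's inequality gives
\[ |\phi^t(z)| \ge e^{-C}|z| \quad \text{and} \quad e^{-C}|\xi| \le |D\phi^t\xi| \le e^C|\xi|. \]
It remains to insert these bounds in the identity
\[ (\phi^t)^*Q - Q = \int_0^t (\phi^s)^* {\mathcal L}_XQ \, ds. \qedhere \]
\end{proof}

\section{Monotone diffeomorphisms of the sphere with small entropy} \label{section: models}

Let $\T := \R^2/\Z^2$, with coordinates $(x,y)$. The involution $-\id$ has four fixed points. The quotient $M := \T/\{\pm\id\}$ is a topological sphere, and we denote by $\Sigma \subseteq M$ the image of the fixed points.

Around each fixed point, translate the coordinates so that the point becomes the origin, and set
\[ u := (x+y)/\sqrt2, \qquad v := (y-x)/\sqrt2, \qquad z := u+iv. \]
Together with the flat charts on $U = M \setminus \Sigma$, the four charts \eqref{equation: chart} make $M$ into a smooth surface. The form $dx \wedge dy$ induces a smooth area form on it, and the flat metric of $U$ is within a bounded ratio of a smooth metric of $M$. Finally, set
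\[ Q := 2 \, dx \, dy = du^2 - dv^2. \]
This is a smooth field of nondegenerate indefinite forms on $U$. Our goal is the following family.

\begin{proposition} \label{proposition: models}
There is a smooth family $(f_s)_{0<s\le 1}$ in $\Symp(M)$ such that:
\begin{enumerate}
\item \label{item: jets} each $f_s$ has the same $1$-jet as the identity at every point of $\Sigma$;
\item \label{item: quantitative} for each $s_0>0$, there is $c>0$ such that
\[ Q(Df_s\xi) - Q(\xi) \ge c \, \dist(p,\Sigma) \, |\xi|^2 \]
for all $s \in [s_0,1]$, $p \in U$ and $\xi \in T_pM$;
\item \label{item: small entropy} $h(f_s)$ tends to $0$ with $s$.
\end{enumerate}
\end{proposition}

We first work on the torus. Let $\beta \ge 0$ be a smooth even function of integral $1$, supported in $[-1/8,1/8]$. For $0<s\le 1$, set
\[ \beta_s(y) := \sum_{n \in \Z} \frac1s \, \beta \Big( \frac{y - 1/4 - n/2}{s} \Big). \]
This function is even and $1/2$-periodic. It vanishes on $[-1/8,1/8]$ and has integral $1$ over a period. For $0<a<2$, define
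\[ \psi_{a,s}(y) := ay + (1-a/2) \int_0^y \beta_s. \]
Then $\psi_{a,s}$ is odd, its derivative is positive, and $\psi_{a,s}(y+1/2) = \psi_{a,s}(y)+1$. Take $a := \tanh(s/2)$ and $b := \sinh s$, which both lie in $(0,2)$, and set
\[ A_s(x,y) := (x + \psi_{a,s}(y), \, y), \qquad B_s(x,y) := (x, \, y + \psi_{b,s}(x)). \]
The composition $F_s := A_s \circ B_s \circ A_s$ is an area-preserving diffeomorphism of $\T$. It commutes with $-\id$ and fixes the four fixed points of $-\id$.

\begin{lemma} \label{lemma: toral maps}
The following assertions hold.
\begin{enumerate}
\item \label{item: F monotone} The form $F_s^*Q - Q$ is positive definite everywhere on $\T$.
\item \label{item: F linear} Around each of the four fixed points, $F_s = L^s$ for $|z| \le 1/80$.
\item \label{item: F small} The integral $\int_\T \log \|DF_s\|$ tends to $0$ with $s$.
\end{enumerate}
\end{lemma}

\begin{proof}
\eqref{item: F monotone} We have $A_s^*Q = Q + 2\psi_{a,s}'(y) \, dy^2$ and $B_s^*Q = Q + 2\psi_{b,s}'(x) \, dx^2$. So none of the three factors decreases $Q$. The first factor increases it strictly on any vector which is not horizontal. A nonzero horizontal vector is unchanged by $DA_s$, and $Q$ then increases strictly at the second step.

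\eqref{item: F linear} For $|x|,|y| \le 1/8$, the maps $A_s$ and $B_s$ are linear, of norm at most $3$. Since $9/80<1/8$, the map $F_s$ is linear for $|z| \le 1/80$. Its matrix in the coordinates $(x,y)$ is
\[ \begin{pmatrix} 1+ab & a(2+ab) \\ b & 1+ab \end{pmatrix} = \begin{pmatrix} \cosh s & \sinh s \\ \sinh s & \cosh s \end{pmatrix}, \]
which is that of $L^s$.

\eqref{item: F small} Both $A_s$ and $B_s$ preserve the area. Hence
\begin{align*}
\int_\T \log \|DF_s\| &\le 2\int_0^1 \log(1+\psi_{a,s}') + \int_0^1 \log(1+\psi_{b,s}') \\
&\le 2a + b + 3\int_0^1 \log(1+\beta_s).
\end{align*}
The last integral is at most $\frac s2 \log(1 + s^{-1}\max\beta)$. All these terms tend to $0$ with $s$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{proposition: models}]
Set $\delta := s/300$. On each of the four discs $D = \{|z|<1/80\}$, define
\[ f_s(z) := \delta \, \phi^s(z/\delta), \]
where $\phi^t$ is the flow of Lemma~\ref{lemma: saddle}. Outside these discs, define $f_s := F_s$. The two formulas agree for $s/100 \le |z| < 1/80$. Thus $f_s$ is the composition of $F_s$ with an area-preserving homeomorphism supported in the four discs $\{|z| \le s/100\}$.

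The map $f_s$ commutes with $-\id$, so it induces a homeomorphism of $M$, which we still call $f_s$. By Lemma~\ref{lemma: saddle}\eqref{item: smooth in w}, these homeomorphisms form a smooth family in $\Symp(M)$ and satisfy \eqref{item: jets}.

On $D \setminus \{0\}$, Lemma~\ref{lemma: saddle}\eqref{item: gain} gives
\[ f_s^*Q - Q \ge cs \min(|z|/\delta,1) \, |dz|^2 \ge cs \, |z| \, |dz|^2. \]
Outside the four discs, Lemma~\ref{lemma: toral maps}\eqref{item: F monotone} and compactness give a positive lower bound which is uniform for $s \in [s_0,1]$. This proves \eqref{item: quantitative}. In particular, each $f_s$ is monotone.

Finally, $f_s$ differs from $F_s$ only on a set of area $O(s^2)$. On this set, the norm of $Df_s$ for the flat metric is bounded independently of $s$, by Lemma~\ref{lemma: saddle}\eqref{item: gain}. As $\log\|DF_s\| \ge 0$, the inequality \eqref{equation: entropy} yields
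\[ h(f_s) \le \int_\T \log \|DF_s\| + O(s^2). \]
Assertion \eqref{item: small entropy} now follows from Lemma~\ref{lemma: toral maps}\eqref{item: F small}.
\end{proof}

\section{Perturbations which preserve four $1$-jets remain monotone} \label{section: stability}

We keep the notation of the previous section. The gain in Proposition~\ref{proposition: models}\eqref{item: quantitative} vanishes only to first order at $\Sigma$. This is why prescribing $1$-jets is enough.

\begin{lemma} \label{lemma: stability}
For each $s_0>0$, there is $\varepsilon>0$ with the following property. Let $s \in [s_0,1]$, and let $g \in \Symp(M)$ be $\varepsilon$-close to $f_s$ in the $C^2$ topology. If $g$ and $f_s$ have the same $1$-jet at every point of $\Sigma$, then $g$ belongs to $\MM(Q)$.
\end{lemma}

\begin{proof}
Clearly $g(\Sigma) = \Sigma$. Below, $C$ stands for various constants which are independent of $s$, $g$ and $\varepsilon$.

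We first work in the chart $w$ at a point of $\Sigma$. By Proposition~\ref{proposition: models}\eqref{item: jets}, there is $\rho>0$ such that
\[ |w|/2 \le |f_s(w)| \le 2|w| \quad \text{for } |w| \le \rho \text{ and } s \in [s_0,1]. \]
For $|w| \le \rho$, Taylor's formula gives
\[ |g(w) - f_s(w)| \le C\varepsilon|w|^2 \quad \text{and} \quad \|D_wg - D_wf_s\| \le C\varepsilon|w|. \]
If $\varepsilon$ is small, the segment from $f_s(w)$ to $g(w)$ therefore stays at distance at least $|w|/4$ from the origin. The coefficients of $Q$ are homogeneous of degree $0$. So they are bounded, and their gradients are at most $C/|w|$ along this segment. Hence their values at $g(w)$ and at $f_s(w)$ differ by at most $C\varepsilon|w|$. Combining this with the estimate on the differentials, we obtain
\[ |Q(Dg\,\xi) - Q(Df_s\,\xi)| \le C\varepsilon \, |w| \, |\xi|^2 \]
for every tangent vector $\xi$ at a point $w$ with $0<|w| \le \rho$. For small $\varepsilon$, this is less than the gain in Proposition~\ref{proposition: models}\eqref{item: quantitative}. Thus $g^*Q - Q$ is positive definite on the four punctured discs of radius $\rho$.

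The points outside the four open discs, and their images under the maps $f_s$ with $s \in [s_0,1]$, lie in a compact subset of $U$. At those points $f_s^*Q - Q$ is uniformly positive definite. This property passes to every $g$ which is sufficiently $C^1$-close to $f_s$.
\end{proof}

\section{All Bernoulli shifts of finite entropy occur in $\Aut_\omega(\Sph)$} \label{section: conclusion}

It remains to assemble the pieces.

\begin{proof}[Proof of Theorem~\ref{theorem: main}]
The surface $M$ of Section~\ref{section: models} is diffeomorphic to $\Sph$. By Moser's theorem \cite{Moser1965}, we may identify them so that the area form of $M$ becomes a constant multiple of $\omega$. We thus regard $\Sigma$, $Q$ and the maps $f_s$ as living on $\Sph$.

By Proposition~\ref{proposition: monotone} we have $h(f_1)>0$. Choose an integer $n \ge 1$ such that $\eta/n < h(f_1)$. By Proposition~\ref{proposition: models}\eqref{item: small entropy}, there is $s_0>0$ such that $h(f_{s_0}) < \eta/n$.

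Apply Theorem~\ref{theorem: density} to the path $(f_s)_{s \in [s_0,1]}$, to the set $\Sigma$, and to $r=2$. We get a continuous path $(g_s)$ in $\Aut_\omega(\Sph)$. If the approximation is close enough, Lemma~\ref{lemma: stability} shows that this path lies in $\MM(Q)$. Since $h$ is continuous on $\MM(Q)$, we may also assume that
\[ h(g_{s_0}) < \eta/n < h(g_1). \]
For the same reason, the function $s \mapsto h(g_s)$ is continuous. So it takes the value $\eta/n$ at some $s$.

The map $g := g_s^n$ belongs to $\Aut_\omega(\Sph) \cap \MM(Q)$ and has entropy $\eta$. By Proposition~\ref{proposition: monotone}, it is Bernoulli with exponents $\pm\eta$. By Ornstein's theorem, it is isomorphic to any Bernoulli shift of entropy $\eta$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{corollary: smooth implies birational}]
Let $f$ be such a diffeomorphism. By ergodicity its exponent $\chi$ is constant almost everywhere. Theorem~\ref{theorem: Pesin} shows first that $\chi = h(f)$, which is finite and positive, and then that $f$ is Bernoulli. Apply Theorem~\ref{theorem: main} with $\eta = h(f)$.
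\end{proof}

\appendix

\section{The other real rational surfaces} \label{section: other surfaces}

We now prove Proposition~\ref{proposition: all rational surfaces}. By Comessatti's theorem, the real locus of a smooth projective rational real surface is a sphere, a torus, or a connected nonorientable surface. By a theorem of Biswas and Huisman \cite{BiswasHuisman2007}, two such surfaces with diffeomorphic real loci are related by a birational diffeomorphism. It is therefore enough to treat one surface of each topological type.

\begin{proof}[Proof of Proposition~\ref{proposition: all rational surfaces}]
The case of the sphere is Theorem~\ref{theorem: main}.

For the torus, use the model $\{(z,w) \in \C^2, \; |z|=|w|=1\}$, which is the real locus of a product of two conics. Write $z = e^{2\pi ix}$ and $w = e^{2\pi iy}$. For $0 \le a<1$, set $m_a(z) := (z-a)/(1-az)$ and
\[ A_a(z,w) := (z \, m_a(w), \, w), \qquad B_a(z,w) := (z, \, w \, m_a(z)). \]
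These are area-preserving birational diffeomorphisms. In the coordinates $(x,y)$ they are shears whose slope is the Poisson kernel
\[ P_a(y) = \frac{1-a^2}{|1-ae^{2\pi iy}|^2} > 0. \]
As in Lemma~\ref{lemma: toral maps}, the map $G_a := B_a \circ A_a$ is monotone for $Q = 2\,dx\,dy$ and $\Sigma = \emptyset$. Moreover, \eqref{equation: entropy} gives $h(G_a) \le 2\int_0^1 \log(1+P_a)$.

When $a \to 1$, the functions $\log(1+P_a)$ tend to $0$ almost everywhere. They are bounded in $L^2$, because $\log(1+P_a) \le \sqrt{P_a}$ and $\int_0^1 P_a = 1$. Hence $h(G_a) \to 0$. By Proposition~\ref{proposition: monotone}, $h(G_a)$ takes every value in $(0,h(G_0)]$. So some power of some $G_a$ is Bernoulli of entropy $\eta$.

For the nonorientable surface of genus $n \ge 1$, start with the map $g$ built in the proof of Theorem~\ref{theorem: main}. It fixes a point $p \in \Sigma$, and its differential at $p$ is the identity. It thus lifts to a birational diffeomorphism of the blow-up of the sphere at $p$, and this lift fixes the exceptional curve pointwise. Blow up $n-1$ distinct real points of this curve and lift again. The resulting real locus is nonorientable of genus $n$.

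The blow-down to $\Sph$ is a diffeomorphism outside finitely many curves. Therefore $\mu$ lifts to an invariant probability measure in the Lebesgue class, and the lifted system is isomorphic to $(\Sph,\mu,g)$. In this last case the density of the measure vanishes along the exceptional curves.
\end{proof}

\end{document}
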